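\documentclass[10pt,reqno]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rr}{rr}

\title{Sharp Alphabetical Nivat Bounds Beyond Convex Windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

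\begin{document}
\begin{abstract}
Colle and Garibaldi proved that a configuration $\eta \in A^{\mathbb{Z}^2}$ using every letter of $A$ is periodic if it has at most $\frac{1}{2}|\mathcal{S}|+|A|-1$ patterns on a quasi-regular set $\mathcal{S}$. We obtain complexity bounds for arbitrary finite windows. The optimal threshold $|\mathcal{S}|+|A|-2$ is shown to hold not only for convex sets, but for all L-convex polyominoes, such as Young diagrams and crosses. For any other window it suffices to subtract the number of holes of $\mathcal{S}$ in its convex hull, and this correction is asymptotically sharp. For blocks, we determine exactly the least complexity of a configuration that needs $r$ identifications of letters to become periodic. For the $n \times n$ block it is $|A|+(n-1)^2+(n-1)\lceil 2\sqrt{r}\,\rceil$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

Let $A$ be a finite alphabet and let $P_{\xi}(n)$ count the words of length $n$ that occur in a sequence $\xi \in A^{\bb{Z}}$. Morse and Hedlund \cite{hedlund} showed that a sequence in which every letter occurs is periodic as soon as $P_{\xi}(n) \leq n+|A|-2$ for some $n$.

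In the plane, words are replaced by blocks. For a configuration $\eta \in A^{\bb{Z}^2}$, let $P_{\eta}(n,k)$ count the patterns of width $n$ and height $k$ that occur in $\eta$. We call $\eta$ periodic if it is invariant under a non-zero translation, doubly periodic if it is invariant under two independent ones, and aperiodic if it has no period. In 1997, Nivat \cite{nivat} proposed the following statement.

\medbreak\noindent{\bf Conjecture} (Nivat). {\it A configuration $\eta \in A^{\bb{Z}^2}$ with $P_{\eta}(n,k) \leq nk$ for some $n,k \in \bb{N}$ is periodic.}\medbreak

Periodicity was derived from the bounds $nk/144$, $nk/16$ and $nk/2$ in \cite{epifanio}, \cite{quas} and \cite{van}, respectively. Blocks with a side of length $2$, $3$ or $4$ were treated in \cite{tijdeman}, \cite{van1} and \cite{colle2}. Kari and Szabados \cite{kari} introduced annihilating polynomials and proved that an aperiodic configuration satisfies $P_{\eta}(n,k) \leq nk$ for only finitely many pairs $(n,k)$. Their method led to the conjecture for sums of two periodic configurations \cite{szabados} and, with arbitrary convex windows, for uniformly recurrent configurations \cite{moutot2}. For general non-convex windows the analogous statement is false \cite{cassaigne,moutot1}.

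The work closest to the present one is that of Colle and Garibaldi \cite{colle}, who brought the alphabet into the bound. They proved that a configuration containing all letters of $A$ is periodic if it has at most $\frac{1}{2}|\cS|+|A|-1$ patterns on a quasi-regular set $\cS$, that is, on a convex set whose edges come in antiparallel pairs of equal size.

Our main result (Theorem~\ref{main_result}) contains Nivat's conjecture and its convex version, with the bound $|\cS|+|A|-2$. Its purpose is to go further in both of the directions opened in \cite{colle}, the window and the alphabet.

As to the window, the same bound holds for all L-convex polyominoes (Definition~\ref{dfn_windows}). These may be very far from convex. For instance, $\{(i,j) \in \bb{N}^2 : ij \leq N\}$ is L-convex and has about $N\log N$ points, while its largest block has $N$ points and its convex hull has about $N^2/2$. For a completely arbitrary window, the bound has to be lowered by at most the number of lattice points of $\conv(\cS)$ missing from $\cS$.

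As to the alphabet, suppose that $\eta$ contains all letters of $A$ and that $r \geq 1$ identifications of two letters are needed to make it periodic. We show that
\begin{equation}\label{eq_intro}
P_{\eta}(n,k) \geq nk+|A|-1+\gamma_r(n,k),
\end{equation}
where
$$\gamma_r(n,k) := \min\big\{(k-1)(a-1)+(n-1)(b-1) : a,b \in \bb{N},\ ab \geq r\big\},$$
and that (\ref{eq_intro}) is sharp for all values of $n$, $k$, $|A|$ and $r$. The case $r=1$ is the alphabetical form of Nivat's conjecture. As $r$ grows, a term of Brunn-Minkowski type appears, since (\ref{eq_intro}) gives
$$P_{\eta}(n,k) \geq |A|-r+\Big(\sqrt{r}+\sqrt{(n-1)(k-1)}\Big)^2.$$

For an example, paint the cells of an $a \times a$ square with $a^2$ different colours and the rest of the plane with one more colour. Here $|A| = a^2+1$, $r = a^2$ and $P_{\eta}(n,n) = (n+a-1)^2+1$. This is equality in (\ref{eq_intro}), and it exceeds $n^2+|A|-1$ by $2(n-1)(a-1)$.

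\section{Initial concepts and main result}
\label{sec2}

We write $\bb{N} = \{1,2,\ldots\}$. For $u \in \bb{Z}^2$, the shift $T^u$ is given by $(T^u\eta)_g := \eta_{g+u}$. A \emph{window} is a finite nonempty set $\cS \subset \bb{Z}^2$, and $P_{\eta}(\cS)$ is the number of restrictions $(T^u\eta)|_{\cS}$ with $u \in \bb{Z}^2$. The block of width $n$ and height $k$ is $R_{n,k} := \{0,\ldots,n-1\} \times \{0,\ldots,k-1\}$. It \emph{fits} in $\cS$ if one of its translates is contained in $\cS$. We put
$$\rho(\cS) := \big|\{(n,k) \in \bb{N}^2 : R_{n,k} \textrm{ fits in } \cS\}\big|, \qquad h(\cS) := \big|(\conv(\cS) \cap \bb{Z}^2) \setminus \cS\big|.$$
The points counted by $h(\cS)$ are the \emph{holes} of $\cS$.

\begin{definition}\label{dfn_windows}
A window $\cS$ is convex if $h(\cS) = 0$. It is L-convex if any two of its points are joined inside $\cS$ by a lattice path made of one horizontal and one vertical segment, in either order and possibly of length zero.
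\end{definition}

L-convex polyominoes were introduced in \cite{restivo}. They include Young diagrams, crosses and T-shapes. The next definition is a quantitative variant of the periodicity by projection of Kamae and Rao \cite{kamae}. A \emph{projection} of $\eta$ is a configuration $\phi \circ \eta$, where $\phi$ is any map defined on the alphabet.

\begin{definition}
Suppose that $\eta \in A^{\bb{Z}^2}$ contains all letters of $A$. Its defect $r(\eta)$ is the least value of $|A|-|\phi(A)|$ over all periodic projections $\phi \circ \eta$.
\end{definition}

Thus $0 \leq r(\eta) < |A|$, and $r(\eta) = 0$ exactly when $\eta$ is periodic. Our main result reads as follows.

\begin{theorem}\label{main_result}
Let $\eta \in A^{\bb{Z}^2}$ be an aperiodic configuration that contains all letters of $A$, let $r = r(\eta)$, and let $\cS$ be any window.
\begin{enumerate}
\item[(i)] If $k$ is the greatest height of a block that fits in $\cS$, and $n$ is the greatest integer such that $R_{n,k}$ fits in $\cS$, then
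$$P_{\eta}(\cS) \geq \rho(\cS)+|A|-1+\gamma_r(n,k).$$
\item[(ii)] One also has $P_{\eta}(\cS) \geq |\cS|-h(\cS)+|A|-1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor_periodic}
A configuration $\eta \in A^{\bb{Z}^2}$ that contains all letters of $A$ is periodic in each of the following cases:
\begin{enumerate}
\item[(a)] $P_{\eta}(\cS) \leq |\cS|+|A|-2$ for some window $\cS$ that is L-convex or convex;
\item[(b)] $P_{\eta}(\cS) \leq \frac{1}{2}|\cS|+|A|-1$ for some window $\cS$ containing more than two thirds of the lattice points of its convex hull.
\end{enumerate}
\end{corollary}
\begin{proof}
The convex case of (a) follows from part (ii) of the theorem, and so does (b), where $h(\cS) < \frac{1}{2}|\cS|$. Let $\cS$ be L-convex. Its rows and columns are intervals. The sets of ordinates of any two columns are nested, for otherwise there would be $(i,j),(i',j') \in \cS$ with $(i,j'),(i',j) \notin \cS$. Hence the columns with at least $j$ points all contain the ordinates of the shortest among them, and they are consecutive. If there are $n_j \geq 1$ such columns, then $R_{n_j,j}$ fits in $\cS$. So $\rho(\cS) \geq \sum_j n_j = |\cS|$, and part (i) applies.
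\end{proof}

Since $\rho(R_{n,k}) = nk$, part (i) gives (\ref{eq_intro}). Together with Proposition~\ref{pps_sharp_blocks}, this solves the extremal problem for blocks.

\begin{corollary}\label{cor_exact}
For $n,k \in \bb{N}$ and $1 \leq r < |A|$, the minimum of $P_{\eta}(n,k)$ over all configurations of defect $r$ that contain all letters of $A$ is $nk+|A|-1+\gamma_r(n,k)$.
\end{corollary}

\begin{remark}
For convex and L-convex windows, the bound in Corollary~\ref{cor_periodic}(a) is optimal. For $r \geq 2$, however, we do not determine the least complexity on all such windows. The natural candidate is $|A|-r+\min_{|B|=r}|\cS+B|$, and we leave this question open.
\end{remark}

Both parts of the theorem are proved by regarding $P_{\eta}(\cS)$ as the dimension of an algebra of functions. For (i), we read the columns of a configuration as paths in a graph of least possible rank, and show that this rank increases strictly when the columns are thickened. The main tool is Jaikin-Zapirain's inertia theorem for free groups \cite{jaikin}. For (ii), we start from the annihilators of Kari and Szabados \cite{kari}, and make up for the linear relations among shifted letters by translates of one quadratic expression supported in a zonotope. This last idea is not claimed as new. We recall it from an informally circulated manuscript on star configurations and convex windows, for which we cannot give a reference and from which no statement is assumed.

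Section~\ref{sec3} gathers the tools. Section~\ref{sec4} produces the quadratic expressions and Section~\ref{sec5} treats the graphs. Section~\ref{sec6} contains the examples showing that the bounds are sharp, and Theorem~\ref{main_result} is proved in Section~\ref{sec7}.

\section{Fundamental notions and facts}
\label{sec3}

\subsection{Finite algebras}

Let $\cM$ be the algebra of functions $\bb{Z}^2 \to \bb{C}$ with finite range. For a configuration $\zeta$ over any finite alphabet, let $\cA(\zeta) \subset \cM$ consist of its complex-valued projections. We call $\cA(\zeta)$ a \emph{finite algebra}. Its dimension is the number of letters occurring in $\zeta$, and its unital subalgebras are the algebras of the projections of $\zeta$. A subspace of $\cM$ is \emph{periodic} if its elements have a common period.

In these terms, $r(\eta)$ is the least codimension of a periodic unital subalgebra of $\cA(\eta)$. The algebra $\cA(\eta,\cS)$ generated by the $T^u\cA(\eta)$, $u \in \cS$, is the finite algebra of the configuration $g \mapsto (T^g\eta)|_{\cS}$, so that
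$$\dim \cA(\eta,\cS) = P_{\eta}(\cS).$$

Write $X := T^{(1,0)}$ and $Y := T^{(0,1)}$. Then $\cM$ is a module over the ring $\cR := \bb{C}[X^{\pm 1},Y^{\pm 1}]$. We will use three elementary facts of linear algebra.

\begin{lemma}\label{lem_sumset}
Let $L \neq 0$ be a finite-dimensional subspace of a torsion-free module over a ring of complex Laurent polynomials. If $m_1,\ldots,m_n$ are distinct monomials, then $\dim (m_1L+\cdots+m_nL) \geq \dim L+n-1$.
\end{lemma}
\begin{proof}
Embed the module generated by $L$ in a free module. Order the monomials of the latter first by component and then lexicographically, and suppose $m_1 < \cdots < m_n$. The leading monomials of the non-zero elements of $L$ form a set $B$ with $|B| = \dim L$. Those of $\sum m_iL$ include the distinct monomials $m_1\beta$, $\beta \in B$, and $m_i \max B$, $2 \leq i \leq n$.
\end{proof}

\begin{lemma}\label{lem_sylvester}
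Let $p = \sum p_jz^j$ and $\tilde{p} = \sum \tilde{p}_jz^j$ be coprime polynomials of degree $d$ over a field. If vectors $x_0,\ldots,x_N$, with $N+1 \geq 2d$, satisfy
$$\sum_j p_jx_{j+l} = \sum_j \tilde{p}_jx_{j+l} = 0 \quad \textrm{for } 0 \leq l \leq N-d,$$
then they all vanish.
\end{lemma}
\begin{proof}
By B\'ezout's identity, the polynomials $z^lp$ and $z^l\tilde{p}$, $0 \leq l \leq N-d$, span all polynomials of degree at most $N$. The linear map $z^j \mapsto x_j$ vanishes on them.
\end{proof}

\begin{lemma}\label{lem_pencil}
Let $V \subset U$ be finite-dimensional subspaces of $\cM$ with $YV \subset U$ and $\dim U-\dim V \leq m$. For any $F_0,\ldots,F_m \in U$, there are $f_0,\ldots,f_m \in \bb{C}[t]$, not all zero, and a polynomial $\sigma(t)$ with coefficients in $V$ such that
$$\sum_i f_i(t)F_i = (t-Y)\sigma(t).$$
In particular, $\sum_i f_i(Y)F_i = 0$.
\end{lemma}
\begin{proof}
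The map $t-Y$ from $V \otimes \bb{C}(t)$ to $U \otimes \bb{C}(t)$ is injective, as one sees from leading coefficients. So its cokernel has dimension at most $m$. Take a dependence among the $F_i$ in the cokernel and clear denominators. For the last assertion, apply the linear map $t^jF \mapsto Y^jF$.
\end{proof}

\subsection{Annihilators}

Let $\cT \subset \cM$ be the submodule of functions annihilated by a non-zero element of $\cR$, so that $\cM/\cT$ is torsion-free. Let $\cD \subset \cT$ consist of the doubly periodic functions. The following observations will be used freely.
\begin{enumerate}
\item[(F1)] If $F \in \cM$ and $(T^w-1)^2F = 0$, then $(T^w-1)F = 0$, because a bounded arithmetic progression is constant.
\item[(F2)] If $F \in \cM$ and $\cR F$ is finite-dimensional, then $F \in \cD$. Indeed, the translates of $F$ are then determined by their values on a fixed finite set, so there are finitely many. In the same way, a two-sided sequence with finite range and linearly dependent translates is periodic.
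\item[(F3)] $\cD \cdot \cT \subset \cT$. Indeed, $\cD$ is spanned by characters $\chi$, and if $\sum f_uT^u$ annihilates $F$, then $\sum f_u\chi(u)^{-1}T^u$ annihilates $\chi F$.
\end{enumerate}

\begin{theorem}[Kari and Szabados {\cite[Section~3]{kari}}]\label{thm_KS}
Every integer-valued $F \in \cT$ is annihilated by a product $(T^{w_1}-1)\cdots(T^{w_m}-1)$, where $w_1,\ldots,w_m \in \bb{Z}^2$ are non-zero and pairwise non-parallel.
\end{theorem}

We call $W \subset \cT$ \emph{admissible} if it is spanned by finitely many integer-valued functions and is not periodic. The next lemma adapts the description of annihilators in \cite{kari} to such spaces.

\begin{lemma}\label{lem_structure}
For every admissible space $W$ there is a product $\Phi = \pi_1\cdots\pi_s$ of distinct factors $\pi_i = T^{v_i}-\omega_i$ with $\Phi W \subset \cD$. Here the $\omega_i$ are roots of unity and the $v_i$ are primitive vectors, any two of them equal or non-parallel. Moreover, the maps
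$$\lambda_i : \cR W \to \cM/\cD, \qquad \lambda_i(F) := (\Phi/\pi_i)F+\cD,$$
and the vectors $v_i$ satisfy the following conditions:
\begin{enumerate}
\item[(i)] $\lambda_i(W) \neq 0$, and $\lambda_i(\cR W)$ is a torsion-free module over $\cR/(\pi_i)$;
\item[(ii)] each function in $(\Phi/\pi_i)W$ has a period parallel to $v_i$;
\item[(iii)] $s \geq 2$ and $v_1 \neq v_2$.
\end{enumerate}
In particular, $\Phi$ divides every element of $\cR$ that annihilates $W$.
\end{lemma}
\begin{proof}
Multiply the polynomials given by Theorem~\ref{thm_KS} for the spanning functions, replace parallel vectors by a common multiple, and remove repeated factors by (F1). This yields an annihilator of $W$ that splits into distinct factors of the required form. Let $\Phi$ be a subproduct with the fewest factors such that $\Phi W \subset \cD$.

By minimality $\lambda_i(W) \neq 0$, and clearly $\pi_i$ annihilates the image of $\lambda_i$. Suppose $\pi_iG, fG \in \cD$ with $G \in \cM$ and $f \notin (\pi_i)$. Since $\cR/(\pi_i) \cong \bb{C}[t^{\pm 1}]$, the ideal $(\pi_i,f)$ has finite codimension. Hence $\cR G$ is finite-dimensional and $G \in \cD$ by (F2). This proves (i), and the last assertion follows from it.

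Suppose that $G \in \cM$ and that $\pi_iG$ has a period parallel to $v_i$. Then $(T^{mv_i}-1)^2G = 0$ for some $m \geq 1$, so $G$ also has such a period by (F1). This gives (ii). If all the $v_i$ were equal, the same argument repeated $s$ times would show that $W$ is periodic. So (iii) holds after renumbering.
\end{proof}

We denote by $Z$ the Newton polygon of $\Phi$, that is, the convex hull of its exponents. Newton polygons add under multiplication, so $Z = \sum_i [0,v_i]$. It is centrally symmetric and, by (iii), has non-null area.

\subsection{Labelled graphs and inertia}

For a finitely generated free group $H$, put $\rr(H) := \max\{\rk(H)-1,0\}$.

\begin{theorem}[Jaikin-Zapirain {\cite[Corollary~1.2 and Section~2]{jaikin}}]\label{thm_JZ}
Let $H$ be a finitely generated subgroup of a free group $\bb{F}$ of finite rank. Suppose that $\rk(H) \leq \rk(L)$ for every finitely generated $L$ with $H \leq L \leq \bb{F}$. Then, for every finitely generated $L \leq \bb{F}$,
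$$\sum_{x \in L \backslash \bb{F}/H} \rr(L \cap xHx^{-1}) \leq \rr(L).$$
\end{theorem}

Our graphs are finite and directed, may have loops and multiple edges, and have edges labelled by a finite alphabet $\Sigma$. The \emph{excess} $\exc(\Gamma)$ is the number of edges minus the number of vertices. We let $\rr(\Gamma)$ be the sum of $\max\{\exc(C),0\}$ over the connected components $C$ of $\Gamma$. This number does not increase on passing to a subgraph, and it equals $\exc(\Gamma)$ if every vertex has an outgoing edge.

A \emph{quotient} of $\Gamma$ is its image under a label-preserving morphism. A graph is \emph{folded} if distinct edges with the same label never have the same initial vertex or the same terminal vertex. The \emph{fibre product} $\Gamma \times \Theta$ has pairs of vertices as vertices, and pairs of equally labelled edges as edges.

We recall two facts from Stallings \cite{stallings}. Reading labels embeds the fundamental group of a connected folded graph in the free group on $\Sigma$. If two such graphs represent $H$ and $L$, then the value of $\rr$ on their fibre product is the sum in Theorem~\ref{thm_JZ}. We need a version of that theorem for disconnected graphs.

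\begin{lemma}\label{lem_inertia}
Let $\Gamma$ and $\Theta$ be folded graphs. If no quotient of $\Gamma$ has smaller excess than $\Gamma$, then $\rr(\Gamma \times \Theta) \leq \rr(\Theta)$.
\end{lemma}
\begin{proof}
Suppose that $\Gamma$ has $m$ components. Join a new vertex $o$ to each of them by an edge, using $m$ new labels. The resulting graph $\Gamma^+$ is connected and folded. Based at $o$, it represents a subgroup $H$ of rank $\exc(\Gamma)+m$ of the free group on the enlarged alphabet.

If $L \geq H$ is finitely generated, then $\Gamma^+$ maps to the Schreier graph of $L$. The image $\Delta$ is a connected subgraph, so $\rk(L) \geq \exc(\Delta)+1$. Now $\Delta$ consists of a quotient of $\Gamma$, of $m$ further edges and of at most one further vertex. Hence $\rk(L) \geq \exc(\Gamma)+m = \rk(H)$. Theorem~\ref{thm_JZ}, applied to each component of $\Theta$, gives $\rr(\Gamma \times \Theta) \leq \rr(\Gamma^+ \times \Theta) \leq \rr(\Theta)$.
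\end{proof}

\section{Products without annihilators}
\label{sec4}

In this section we show that an admissible space always has a product of two nearby translates outside $\cT$. Let $\bb{K} = \bb{C}(x,y)$ be the field of fractions of $\cR$, where $x$ and $y$ stand for $X$ and $Y$ regarded as scalars. The module $\cM/\cT$ embeds in the $\bb{K}$-vector space $\cE := \bb{K} \otimes_{\cR} \cM$. Let $[F,G] \in \cE$ denote the class of the pointwise product $FG$. This bracket is symmetric and $\bb{C}$-bilinear, it vanishes exactly when $FG \in \cT$, and
\begin{equation}\label{eq_equivariance}
[X^iY^jF,X^iY^jG] = x^iy^j[F,G].
\end{equation}

\begin{proposition}\label{pps_product}
Let $W$ be admissible and let $Z$ be the associated polygon. There are $F,G \in W$ and $u \in (Z-Z) \cap \bb{Z}^2$ such that $F \cdot T^uG \notin \cT$.
\end{proposition}
\begin{proof}
Choose $F,G \in W$ such that $F_1 := (\Phi/\pi_1)F$ and $G_1 := (\Phi/\pi_2)G$ are not in $\cD$, and put $q(u) := [F,T^uG]$.

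We first show that $q$ is not identically zero. By Lemma~\ref{lem_structure}, $F_1$ has a period $w$ and $G_1$ has a period $w'$ independent of $w$. Let $\Lambda := \bb{Z}w+\bb{Z}w'$. As $\Lambda$ has finite index and $F_1,G_1 \notin \cD$, there are $g,g' \in \bb{Z}^2$ for which the sequences $\alpha(j) := F_1(g+jw')$ and $\beta(i) := G_1(g'+iw)$ are not periodic. The function
$$H := \mathbf{1}_{g+\Lambda} \cdot F_1 \cdot T^{g'-g}G_1$$
takes the value $\beta(i)\alpha(j)$ at $g+iw+jw'$. By (F2), its translates by vectors of $\Lambda$ are linearly independent. Translates by vectors in different cosets have disjoint supports, so $H \notin \cT$. By (F3), $[F_1,T^{g'-g}G_1] \neq 0$. This element is a $\bb{K}$-linear combination of values of $q$, by (\ref{eq_equivariance}).

Write $\Phi = \sum_e \varphi_eT^e$. By (F3), we have $[F,T^u\Phi G] = [\Phi F,T^uG] = 0$. That is,
\begin{equation}\label{eq_two_recurrences}
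\sum_e \varphi_e\,q(u+e) = 0 \quad \textrm{and} \quad \sum_e \varphi_e\,T^e q(u-e) = 0 \qquad \forall\ u \in \bb{Z}^2,
\end{equation}
where $T^e$ acts as a scalar of $\bb{K}$.

Suppose, by contradiction, that $q$ vanishes on $Z-Z$. Let $\tau > 1$ be the least number such that $q$ does not vanish identically on $D := \tau(Z-Z)$. Then $q$ vanishes in the interior of $D$. Since $-Z$ is a translate of $Z$, we may write $D = Z+Z'$, where $Z'$ is a translate of $(2\tau-1)Z$.

Consider an open edge $J$ of $D$ that contains a lattice point. It is parallel to one of the $v_i$, say $v$. Let $p(z) := \prod_{v_i = v}(z-\omega_i)$ and $d := \deg p$. The terms of $\Phi$ on either edge of $Z$ parallel to $v$ form a unit multiple of $p(T^v)$. The length of $J$ is $2\tau d\|v\|$, so $J$ contains at least $2d$ lattice points.

Any $d+1$ consecutive ones are the lattice points of the corresponding edge of a lattice translate $Z+z$. Here $z$ lies in the corresponding open edge of $Z'$, so the rest of $Z+z$ lies in the interior of $D$. As $Z+z$ is also a lattice translate of $-Z$, both equations in (\ref{eq_two_recurrences}) apply. They say that the values of $q$ along $J$ satisfy the recurrences with polynomials $p(z)$ and $z^dp(T^v/z)$. The roots of the first are constants, and those of the second are the non-constant elements $T^v/\omega_i$ of $\bb{K}$. By Lemma~\ref{lem_sylvester}, $q$ vanishes on $J$.

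Finally, a vertex of $D$ that is a lattice point is a vertex of a lattice translate of $Z$ contained in $D$ and containing no other vertex of $D$. The first equation in (\ref{eq_two_recurrences}) shows that $q$ vanishes there too. Thus $q$ vanishes on $D$, a contradiction.
\end{proof}

The algebra in the next proposition is only assumed to contain horizontal translates of a function, so it need not contain the product just found. A bound on dimensions makes up for this.

\begin{proposition}\label{pps_not_torsion}
Let $c \in \cM$ be integer-valued and aperiodic, let $m \geq 0$, and let $U$ be a finite algebra containing $c,Xc,\ldots,X^mc$. If $U$ has a subspace $V$ of codimension at most $m$ with $YV \subset U$, then $U \not\subset \cT$.
\end{proposition}
\begin{proof}
Suppose $U \subset \cT$. Then $[U,U] = 0$ and $W := \bb{C}c$ is admissible. Lemma~\ref{lem_pencil} gives a non-zero polynomial $f(X,t) = \sum_{i=0}^d f_i(t)X^i$, with $d \leq m$, and a polynomial $\sigma(t)$ with coefficients in $V$ such that
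\begin{equation}\label{eq_relation}
f(X,t)c = (t-Y)\sigma(t).
\end{equation}
Replacing $c$ by some $X^ic$ and lowering $d$, we may assume that $f_0f_d \neq 0$, while still $c,\ldots,X^dc \in U$. Since $f(X,Y)c = 0$, the polynomial $\Phi$ divides $f(X,Y)$. So $Z$ has horizontal width at most $d$.

Consider the formal series
$$g_i := \sum_{j \geq 0} t^{-j}\,[X^iY^jc,c], \qquad -d \leq i \leq d,$$
in the $\bb{K}(t)$-vector space $\cE((t^{-1}))$. Apply $\sum_{j \geq 0} t^{-j}Y^j$ to (\ref{eq_relation}). The right-hand side becomes $t\sigma(t)$, whose coefficients lie in $U$. Taking the bracket with $X^lc$ and using (\ref{eq_equivariance}), we get
\begin{equation}\label{eq_first}
\sum_{i=0}^d f_i(t)\,g_{i-l} = 0, \qquad 0 \leq l \leq d.
\end{equation}
Next apply $\sum_{j \geq 0} t^jY^{-j}$ to (\ref{eq_relation}). The right-hand side becomes $-Y\sigma(t)$, whose coefficients also lie in $U$. Taking the bracket with $X^ic$, for $0 \leq i \leq d$, gives
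$$\sum_{l=0}^d f_l(t)\,x^l\sum_{j \geq 0} t^jy^{-j}\,[X^{i-l}Y^jc,c] = 0$$
in $\cE[[t]]$. Substituting $y/t$ for $t$, we obtain
\begin{equation}\label{eq_second}
\sum_{l=0}^d f_l(y/t)\,x^l\,g_{i-l} = 0, \qquad 0 \leq i \leq d.
\end{equation}

The recurrences (\ref{eq_first}) and (\ref{eq_second}) have polynomials $f(z,t)$ and $z^df(x/z,y/t)$, both of degree $d$ in $z$. The roots of the first are algebraic over $\bb{C}(t)$. Those of the second have the form $x/\theta$, with $\theta \neq 0$ algebraic over $\bb{C}(y,t)$. So the two are coprime, and Lemma~\ref{lem_sylvester} shows that all the $g_i$ vanish.

Thus $[X^iY^jc,c] = 0$ for $|i| \leq d$ and $j \geq 0$. By symmetry and (\ref{eq_equivariance}), this also holds for $j < 0$. As $Z-Z \subset [-d,d] \times \bb{R}$, we contradict Proposition~\ref{pps_product}.
\end{proof}

\section{Minimal carriers}
\label{sec5}

We now study the graphs in which all columns of a configuration can be read. Rauzy graphs are examples, but it is essential to allow all others.

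\begin{definition}
A carrier of $\zeta \in \Sigma^{\bb{Z}^2}$ is a labelled graph $\Gamma$ without isolated vertices, together with a map $\xi$ from $\bb{Z}^2$ onto its set of edges, such that each edge $\xi_g$ has label $\zeta_g$ and ends where $\xi_{g+(0,1)}$ starts. The least excess of a carrier of $\zeta$ is denoted by $\kappa(\zeta)$, and a carrier attaining it is called minimal.
\end{definition}

Every configuration has a carrier with one vertex. In any carrier, each vertex has an outgoing edge, so $\exc(\Gamma) = \rr(\Gamma) \geq 0$. Quotients of carriers are carriers. A carrier of $\zeta$ becomes a carrier of any projection $\zeta'$ by relabelling, so $\kappa(\zeta') \leq \kappa(\zeta)$. Given carriers $(\Gamma,\xi)$ and $(\Theta,\vartheta)$ of $\zeta$, let $\Gamma \vee \Theta$ be the subgraph of $\Gamma \times \Theta$ formed by the edges $(\xi_g,\vartheta_g)$ and their endpoints. It is again a carrier of $\zeta$.

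Put $U(\Gamma) := \cA(\xi)$ and let $V(\Gamma) \subset U(\Gamma)$ consist of the functions that depend only on the initial vertex of $\xi_g$. Then
\begin{equation}\label{eq_carrier_algebra}
YV(\Gamma) \subset U(\Gamma) \quad \textrm{and} \quad \dim U(\Gamma)-\dim V(\Gamma) = \exc(\Gamma).
\end{equation}
Let $\langle\Gamma\rangle$ be the $\bb{C}(Y)$-span of the image of $U(\Gamma)$ in $\bb{C}(Y) \otimes_{\bb{C}[Y^{\pm 1}]} \cM$. By Lemma~\ref{lem_pencil}, its dimension over $\bb{C}(Y)$ is at most $\exc(\Gamma)$. Clearly $\langle\Gamma \vee \Theta\rangle$ contains both $\langle\Gamma\rangle$ and $\langle\Theta\rangle$.

A \emph{fold} identifies two distinct edges with the same label and the same initial (or terminal) vertex, and identifies their other endpoints. Finitely many folds turn any graph into a folded one.

\begin{lemma}\label{lem_fold}
Let $\Gamma'$ be obtained by one fold from a minimal carrier $\Gamma$ of $\zeta$. Then $\Gamma'$ is minimal, $\langle\Gamma'\rangle = \langle\Gamma\rangle$, and $\exc(\Gamma \vee \Theta) \leq \exc(\Gamma' \vee \Theta)$ for every folded carrier $\Theta$ of $\zeta$.
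\end{lemma}
\begin{proof}
We treat two edges $e,e'$ with the same initial vertex. The other case follows by reversing the edges and the vertical axis. The terminal vertices $p,p'$ of $e,e'$ are distinct, for otherwise the fold would lower the excess. Hence $\exc(\Gamma') = \exc(\Gamma)$.

The space $U(\Gamma)$ is spanned by $U(\Gamma')$ and the indicator $\mathbf{1}_e$ of $\{g : \xi_g = e\}$. Let $F$ be the indicator of the set of $g$ such that $\xi_g$ starts at $p$. It does not distinguish $e$ from $e'$, so $F \in U(\Gamma')$. Now $YF$ is the sum of the indicators of the edges ending at $p$. One of these edges is $e$, and none is $e'$. So $\mathbf{1}_e \in YF+U(\Gamma')$, which gives $\langle\Gamma'\rangle = \langle\Gamma\rangle$.

The natural surjection $\Gamma \vee \Theta \to \Gamma' \vee \Theta$ loses one edge for each edge $f$ of $\Theta$ such that $(e,f)$ and $(e',f)$ both occur, and it loses no other edge. If such an $f$ ends at $q$, then the distinct vertices $(p,q)$ and $(p',q)$ occur and are identified. These edges $f$ have the same label and $\Theta$ is folded, so their terminal vertices are distinct. Hence at least as many vertices as edges are lost.
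\end{proof}

\begin{lemma}\label{lem_join}
If $\Gamma$ and $\Theta$ are minimal carriers of $\zeta$ and $\Theta$ is folded, then $\Gamma \vee \Theta$ is minimal.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem_fold}, we may assume that $\Gamma$ is folded too. No quotient of $\Gamma$ has smaller excess, so Lemma~\ref{lem_inertia} gives $\exc(\Gamma \vee \Theta) \leq \rr(\Gamma \times \Theta) \leq \rr(\Theta) = \kappa(\zeta)$.
\end{proof}

Let $\Omega(\zeta)$ be the sum of the spaces $\langle\Gamma\rangle$ over all minimal carriers $\Gamma$ of $\zeta$. By Lemma~\ref{lem_fold}, the folded ones suffice.

\begin{lemma}\label{lem_omega}
The space $\Omega(\zeta)$ has dimension at most $\kappa(\zeta)$ over $\bb{C}(Y)$. If $\zeta'$ is a projection of $\zeta$ with $\kappa(\zeta') = \kappa(\zeta)$, then $\Omega(\zeta') = \Omega(\zeta)$.
\end{lemma}
\begin{proof}
Any finite subset of $\Omega(\zeta)$ lies in $\langle\Theta_1 \vee \cdots \vee \Theta_m\rangle$ for some folded minimal carriers $\Theta_i$. Their join is minimal by Lemma~\ref{lem_join}, which proves the first assertion.

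Every minimal carrier $\Gamma$ of $\zeta$ is, after relabelling, a minimal carrier of $\zeta'$. So $\Omega(\zeta) \subset \Omega(\zeta')$. Conversely, let $\Theta$ be a folded minimal carrier of $\zeta'$. By Lemma~\ref{lem_join}, the carrier $\Gamma \vee \Theta$ of $\zeta'$ has excess $\kappa(\zeta)$. With the original labels of $\Gamma$, it is therefore a minimal carrier of $\zeta$. Hence $\langle\Theta\rangle \subset \langle\Gamma \vee \Theta\rangle \subset \Omega(\zeta)$.
\end{proof}

The following inequality is the key to part (i) of the main result. Note that $U$ may be any finite algebra, not only the algebra of a window.

\begin{proposition}\label{pps_key}
Let $c \in \cM$ be integer-valued and aperiodic. If a finite algebra $U$ contains $c,Xc,\ldots,X^{n-1}c$, then
$$\dim U-\dim (U \cap Y^{-1}U) \geq n.$$
\end{proposition}
\begin{proof}
Let $\zeta^m$ be the configuration $(c,Xc,\ldots,X^{m-1}c)$, with $\zeta^0$ constant. Write $U = \cA(\xi)$ and $U \cap Y^{-1}U = \cA(\nu)$. The letter $\xi_g$ determines $\nu_g$, $\nu_{g+(0,1)}$ and $\zeta^n_g$. Regard it as an edge from $\nu_g$ to $\nu_{g+(0,1)}$ with label $\zeta^n_g$. This defines a carrier of $\zeta^n$ of excess $\dim U-\dim(U \cap Y^{-1}U)$. So it is enough to prove that $\kappa(\zeta^m) \geq m$ for all $m \geq 0$.

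This is clear for $m = 0$. Suppose that $\kappa(\zeta^m) \geq m$ but $\kappa(\zeta^{m+1}) \leq m$. Both $\zeta^m$ and its translate $X\zeta^m$ are projections of $\zeta^{m+1}$, so $\kappa$ equals $m$ on all three. By Lemma~\ref{lem_omega},
$$\Omega(\zeta^m) = \Omega(\zeta^{m+1}) = \Omega(X\zeta^m) = X\Omega(\zeta^m).$$
Thus $\Omega(\zeta^{m+1})$ is $X$-invariant and finite-dimensional over $\bb{C}(Y)$.

Let $\Gamma$ be a minimal carrier of $\zeta^{m+1}$. For $F \in U(\Gamma)$, the images of $F,XF,X^2F,\ldots$ lie in this space and are therefore dependent over $\bb{C}(Y)$. Hence $U(\Gamma) \subset \cT$. But $U(\Gamma)$ contains $c,\ldots,X^mc$ and satisfies (\ref{eq_carrier_algebra}) with $\exc(\Gamma) = m$. This contradicts Proposition~\ref{pps_not_torsion}.
\end{proof}

\section{Extremal configurations}
\label{sec6}

The examples of this section are independent of the preceding results. We begin with finite perturbations of a periodic background.

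\begin{proposition}\label{pps_sharp_blocks}
For $n,k \in \bb{N}$ and $1 \leq r < |A|$, there is a configuration $\eta$ of defect $r$, containing all letters of $A$, with $P_{\eta}(n,k) \leq nk+|A|-1+\gamma_r(n,k)$. When $r = 1$, it satisfies $P_{\eta}(\cS) \leq |\cS|+|A|-1$ for every window $\cS$.
\end{proposition}
\begin{proof}
Let $\psi_{(i,j)} := i \bmod (|A|-r)$. Given $B \subset \bb{Z}^2$ with $|B| = r$, obtain $\eta$ from $\psi$ by writing $r$ distinct new letters on $B$. Then $\psi$ is a projection of $\eta$. A periodic projection $\phi \circ \eta$ has a period in common with $\phi \circ \psi$ and agrees with it outside a finite set. So the two are equal, and $|\phi(A)| \leq |A|-r$. Hence $r(\eta) = r$.

Counting separately the translates of $\cS$ that meet $B$, we get
$$P_{\eta}(\cS) \leq |A|-r+|B-\cS|,$$
which proves the last assertion. Now let $a,b$ attain $\gamma_r(n,k)$, and let $B$ be a Young diagram with $r$ cells, at most $a$ columns and at most $b$ rows. Lengthening first its rows by $n-1$ and then the resulting columns by $k-1$, we find
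$$|B-R_{n,k}| \leq r+(n-1)b+(k-1)(a+n-1) = r+nk-1+\gamma_r(n,k). \qedhere$$
\end{proof}

For non-convex windows we use two lines lying on different cosets of a sublattice, as in \cite{cassaigne,moutot1}.

\begin{lemma}\label{lem_two_lines}
Let $u,v,\delta \in \bb{Z}^2$, with $u,v$ independent, and let $\eta$ be the indicator of $\bb{Z}u \cup (\delta+\bb{Z}v)$. For a finite set $Q \subset \bb{Z}^2$, let $p$ be the number of pairs $(g,g') \in Q^2$ with $g'-g \in \delta+\bb{Z}u+\bb{Z}v$. Then $\eta$ is aperiodic, and every window $\cS \subset Q+\{iu+jv : 0 \leq i,j < M\}$ satisfies
$$P_{\eta}(\cS) \leq pM^2+2|Q|M+1.$$
\end{lemma}
\begin{proof}
A period would be parallel to both $u$ and $v$. The pattern $(T^z\eta)|_{\cS}$ is determined by the traces of $-z+\bb{Z}u$ and $\delta-z+\bb{Z}v$ on $\cS$. If the first set meets $\cS$, it is $g+jv+\bb{Z}u$ with $g \in Q$ and $0 \leq j < M$. If the second does, it is $g'+iu+\bb{Z}v$ with $g' \in Q$ and $0 \leq i < M$. If both do, then $(g,g')$ is one of the $p$ pairs.
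\end{proof}

The first part of the next proposition shows that the term $h(\cS)$ in Theorem~\ref{main_result}(ii) is asymptotically sharp throughout the range where $|\cS|-h(\cS) \geq 0$. The second shows that L-convexity cannot be weakened to convexity along rows and columns, even for connected windows.

\begin{proposition}\label{pps_sharp_windows}
The following assertions hold for $|A| = 2$.
\begin{enumerate}
\item[(i)] For each rational $\theta \in [0,\frac{1}{2}]$ there are an aperiodic $\eta$ and windows $\cS_M$, with $|\cS_M| \to \infty$, whose holes fill a proportion of their convex hulls tending to $\theta$, such that $P_{\eta}(\cS_M) \leq |\cS_M|-h(\cS_M)+O(|\cS_M|^{1/2})$.
\item[(ii)] For each $N \geq 5$ there are an aperiodic $\eta$ and a monotone lattice path $\cS$ such that $P_{\eta}(\cS) \leq 8N^2+12N+5 < 2N^3+N^2 = |\cS|$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Choose an even $q$ such that $m := \theta q^2$ is an integer. Let $u = (q,0)$, $v = (0,q)$ and $\delta = (q/2,q/2)$. Translation by $\delta$ modulo $q$ splits $R_{q,q}$ into pairs. Obtain $Q$ by deleting one point from each of $m$ pairs, so that $p = q^2-2m$. The window $\cS_M := Q+qR_{M,M}$ has $(q^2-m)M^2$ points. Its convex hull lies between squares of sides $q(M-1)$ and $qM$, so $h(\cS_M) = mM^2+O(M)$. Now apply Lemma~\ref{lem_two_lines}.

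(ii) Let $\cS$ consist of the starting points of the steps of the path $((\mathsf{r}^N\mathsf{u}^N)^N\mathsf{r}^N)^N$ from the origin, where $\mathsf{r}$ and $\mathsf{u}$ are unit steps to the right and upwards. Let $Q$ consist of its first $2N$ points. Lemma~\ref{lem_two_lines} applies with $u = (N,N)$, $v = (N^2+N,N^2)$ and $M = N+1$. Since $|Q|^2 = 4N^2$ and $\bb{Z}u+\bb{Z}v$ has index $N^2$, some $\delta$ gives $p \leq 4$. Then $P_{\eta}(\cS) \leq 4(N+1)^2+4N(N+1)+1$.
\end{proof}

\section{Proof of the main result}
\label{sec7}

Throughout this section, $W := \cA(\eta)$ and $U := \cA(\eta,\cS)$. Thus $\dim W = |A|$, $\dim U = P_{\eta}(\cS)$, and $W$ is not periodic.

\begin{proof}[Proof of Theorem~\ref{main_result}(i)]
We first find $a$ and $b$ by looking at one row. Let $E := \cA(\eta,R_{n,1})$ and consider the decreasing sequence of finite algebras
$$E_i := \{F \in \cM : F,XF,\ldots,X^{i-1}F \in E\}, \qquad i \geq 1.$$
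Since $W \subset E_n$, the algebra $E_n$ is not periodic. For large $i$ we have $E_{i+1} = E_i$. Then $X$ permutes the minimal idempotents of $E_i$, so $E_i$ is periodic. Let $a \geq 1$ be the least integer such that $E_{n+a}$ is periodic, and let $b := \dim E_n-\dim E_{n+1}$.

The map $F \mapsto XF$ induces an injection of $E_{i+1}/E_{i+2}$ into $E_i/E_{i+1}$. So the differences $\dim E_i-\dim E_{i+1}$ do not increase with $i$. This has two consequences. First, $W \cap E_{n+a}$ is a periodic unital subalgebra of $W$, whence
\begin{equation}\label{eq_ab}
r \leq \dim W-\dim (W \cap E_{n+a}) \leq \dim E_n-\dim E_{n+a} \leq ab.
\end{equation}
Second,
\begin{equation}\label{eq_row}
\dim E \geq \dim E_n+(n-1)b \geq |A|+(n-1)b.
\end{equation}
The finite algebra $E_{n+a-1}$ is not periodic, so it contains an aperiodic integer-valued function $c$. By definition, $X^ic \in E$ for $0 \leq i < n+a-1$.

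We now turn to the vertical direction. For $1 \leq j \leq k$, let $n_j$ be the greatest integer such that $R_{n_j,j}$ fits in $\cS$. Then $n_j \geq n_k = n$ and $\rho(\cS) = n_1+\cdots+n_k$. The finite algebras
$$U_j := \{F \in \cM : F,YF,\ldots,Y^{j-1}F \in U\}$$
satisfy $U_1 = U$ and $U_{j+1} = U_j \cap Y^{-1}U_j$. If $g+R_{n_j,j} \subset \cS$, then $U_j$ contains $T^gX^iE$ for $0 \leq i \leq n_j-n$. Hence it contains $X^iT^gc$ for $0 \leq i < n_j+a-1$. Proposition~\ref{pps_key} yields
$$\dim U_j-\dim U_{j+1} \geq n_j+a-1, \qquad 1 \leq j < k.$$
Moreover, $\dim U_k \geq \dim E$. Adding these inequalities and using (\ref{eq_row}), we obtain
\begin{align*}
P_{\eta}(\cS) &\geq \sum_{j=1}^{k-1}(n_j+a-1)+|A|+(n-1)b\\
&= \rho(\cS)+|A|-1+(k-1)(a-1)+(n-1)(b-1).
\end{align*}
By (\ref{eq_ab}), the last two terms add up to at least $\gamma_r(n,k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_result}(ii)]
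Translating $\cS$, we assume that $0 \in \cS$. Let $I_0 \subset \cR$ be the span of the monomials $T^u$, $u \in \cS$, and let $V := \sum_{u \in \cS} T^uW$. Then $W \subset V \subset U$.

If $W \not\subset \cT$, we apply Lemma~\ref{lem_sumset} to the image of $W$ in $\cM/\cT$. As $W \cap \cT \subset V \cap \cT$, this gives $\dim V \geq |A|+|\cS|-1$, and we are done.

Suppose then that $W \subset \cT$, so that $W$ is admissible and $V \subset \cT$. With the notation of Lemma~\ref{lem_structure}, let $I_i$ be the space of elements of $I_0$ divisible by $\pi_1\cdots\pi_i$. The result follows by adding the two inequalities
\begin{align}
\dim V-\dim W &\geq |\cS|-\dim I_s-1, \label{eq_linear}\\
\dim U-\dim V &\geq \dim I_s-h(\cS). \label{eq_quadratic}
\end{align}

\medbreak{\it Proof of (\ref{eq_linear}).} Put $\ell_i := \dim I_{i-1}-\dim I_i$, which is the dimension of the image of $I_{i-1}$ in $\cR/(\pi_i) \cong \bb{C}[t^{\pm 1}]$. The image of $I_0$ in this ring is spanned by $m_i$ distinct monomials, where $m_i$ is the number of lines parallel to $v_i$ that meet $\cS$. Thus $\ell_1 = m_1$. For $i \geq 2$, there is $j < i$ with $v_j \neq v_i$, because $v_1 \neq v_2$. The image of $\pi_j$ is then not a unit, so the image of $I_{i-1}$ contains no monomial. Hence $\ell_i \leq m_i-1$ for $i \geq 2$.

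Let $K_0 := \cR W$ and $K_i := K_{i-1} \cap \ker\lambda_i$, and put
$$d_i := \dim \lambda_i(V \cap K_{i-1})-\dim \lambda_i(W \cap K_{i-1}).$$
Since $W \cap K_s \subset V \cap K_s$, we have $\dim V-\dim W \geq d_1+\cdots+d_s$.

If $\lambda_i(W \cap K_{i-1}) \neq 0$, which is the case for $i = 1$, then Lemmas~\ref{lem_sumset} and~\ref{lem_structure}(i) give $d_i \geq m_i-1$. Otherwise, choose $F \in W$ with $\lambda_i(F) \neq 0$. As $\pi_j$ annihilates the image of $\lambda_j$, we have $I_{i-1}F \subset V \cap K_{i-1}$. So $d_i \geq \ell_i$, again by Lemma~\ref{lem_structure}(i). In all cases, $d_1 \geq \ell_1-1$ and $d_i \geq \ell_i$ for $i \geq 2$. Since $\ell_1+\cdots+\ell_s = |\cS|-\dim I_s$, this proves (\ref{eq_linear}).

\medbreak{\it Proof of (\ref{eq_quadratic}).} By Proposition~\ref{pps_product}, there are $F,G \in W$ and a lattice point $u \in Z-Z$ with $H := F \cdot T^uG \notin \cT$.

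There is a vertex $e$ of $Z$ with $e+u \in Z$. To see this, take the centre of $Z$ as origin for a moment, so that $u \in 2Z$. Write $u = \alpha e_1+\beta e_2$, where $e_1,e_2$ are adjacent vertices, $\alpha \geq \beta \geq 0$ and $\alpha+\beta \leq 2$. Then $|\alpha-1|+\beta \leq 1$, so $u-e_1 \in Z$ and the vertex opposite to $e_1$ will do.

Order $\bb{Z}^2$ by a linear form that is injective on $\bb{Z}^2$ and attains its maximum on $Z$ at $e$. The leading exponents of the non-zero elements of $I_s$ form a set $C \subset \cS$ with $|C| = \dim I_s$. Let $g \in C$ be the leading exponent of $\Phi f \in I_s$. Then $g-e$ is the leading exponent of $f$. So $g-e+Z$ lies in the Newton polygon of $\Phi f$, and hence in $\conv(\cS)$. In particular, $g+u \in \conv(\cS)$.

Therefore $g+u \in \cS$ for all but at most $h(\cS)$ points $g \in C$. For each such $g$, the function $T^gH = T^gF \cdot T^{g+u}G$ belongs to $U$. Since $H \notin \cT$, these functions are linearly independent modulo $\cT$, and so modulo $V$. This proves (\ref{eq_quadratic}) and the theorem.
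\end{proof}

\end{document}
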